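# Dantzig's pivot rule does not have polynomial smoothed complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spielman and Teng proved that the simplex method with the shadow-vertex rule has polynomial smoothed complexity, and asked about other pivot rules. We give a negative answer for Dantzig's rule. We construct linear programs with $d$ variables and at most $2d$ constraints on which this rule, started at the slack basis, takes $d^{\Omega(\log d)}$ pivots after *every* perturbation of inverse-polynomial size. All entries may be perturbed, including the zeros. The bound holds with high probability under Gaussian noise of standard deviation up to $d^{-1/2-\delta}$. We also show that the network simplex algorithm with Dantzig's rule has no polynomial smoothed bound, which answers the main open problem of Cornelissen and Manthey. It can take $2^{N^{\Omega(1)}}$ pivots on $N$ nodes even when the costs are independent and uniform on $[0,1]$.

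## 1. Introduction

### Linear programs

In the model of Spielman and Teng [13], an adversary chooses a program $\max\{\bar c^{T}x:\bar Ax\le\bar b\}$ with $d$ variables and $n$ constraints. Each row of $(\bar A,\bar b)$ has Euclidean norm at most 1. Independent $N(0,\sigma^2)$ noise is added to every entry of $(\bar A,\bar b)$. A simplex method has *polynomial smoothed complexity* if its expected number of pivots is polynomial in $n$, $d$ and $1/\sigma$.

*Dantzig's rule* is the textbook rule that enters the variable with the best reduced cost. In inequality form, it writes the objective as a combination of the $d$ constraints of the current basis and releases the one with the most negative multiplier.

The best previous results are as follows.

- **Upper bounds.** The known polynomial bounds use the shadow-vertex rule [13, 14, 6, 9, 2]. The best, for small $\sigma$, is $O(\sigma^{-1/2}d^{11/4}\log^{7/4}n)$, due to Bach and Huiberts [2].
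- **Lower bounds.** Huiberts, Lee and Zhang [9] proved a lower bound on the shadow size, and Bach and Huiberts [2] proved one on the diameter. Both are at most $\sigma^{-1/2}\mathrm{poly}(d)$.
- **Noise that preserves zeros.** In this weaker model the Klee–Minty cube remains exponential for Bland's rule [1]. Christ and Yannakakis [4] proved superpolynomial bounds for several forms of policy iteration. These constructions rely on zero entries staying zero.

Spielman and Teng posed the analysis of the more commonly used pivot rules as an open problem. To my knowledge, no superpolynomial lower bound was known in their model for any standard rule.

**Theorem 1.** There is an absolute constant $C$ with the following property. For all integers $k\ge2$ and $d\ge2^{Ck}$ there is a program $\max\{\bar c^Tx:\bar Ax\le\bar b\}$ with $d$ variables and at most $2d$ constraints, among them the sign constraints $x\ge0$. The vector $\bar c$ and the rows of $(\bar A,\bar b)$ have norm at most 1. Add any matrix of spectral norm at most $2^{-Ck}$ to
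$$\begin{pmatrix}\bar A&\bar b\\ \bar c^T&0\end{pmatrix}.$$
Then the perturbed sign constraints form a feasible basis. Started there, Dantzig's rule makes at least $2^{k^2}$ nondegenerate pivots, however ties are broken.

**Corollary 2.** Fix $\delta\in(0,1]$. For every large $d$ there is an instance with $n\le 2d$ such that, for every $\sigma\le d^{-1/2-\delta}$, Dantzig's rule started at the slack basis makes $d^{\Omega(\delta^2\log d)}$ pivots with probability at least $1-e^{-d/2}$. This holds whether or not the objective is also perturbed.

The starting basis is the usual one and does not depend on the noise. The range of $\sigma$ is nearly the whole range of interest: at $\sigma=d^{-1/2}$ the noise in a row is as large as the row itself.

### Minimum-cost flow

In the smoothed model for flows [3, 5], the adversary chooses the graph, the capacities and the supplies. Each arc cost is drawn independently from an adversarial density $[0,1]\to[0,\phi]$. The successive shortest path algorithm is polynomial in this model [3].

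Network simplex with Dantzig's rule is exponential in the worst case [15]. For $N$ nodes, $m$ arcs and a prescribed initial tree, Cornelissen and Manthey [5] proved a smoothed lower bound of $\Omega(m\min\{N,\phi\}\phi)$. Their main open problem was a smoothed upper bound. We show that no polynomial one exists.

**Theorem 3.** For infinitely many $N$ there are networks with $N$ nodes and $O(N)$ arcs, each with a fixed feasible initial tree, on which network simplex with Dantzig's rule makes

- **(a)** $2^{\Omega(\sqrt N)}$ nondegenerate pivots with probability 1, for suitable densities with $\phi=O(N^{3/2})$;
- **(b)** $2^{\Omega(N^{1/9})}$ nondegenerate pivots with probability $1-o(1)$, for $\phi=1$.

The two parts use different families of networks.

### The idea behind Theorem 1

By a theorem of Kitahara and Mizuno [11], a superpolynomial run of Dantzig's rule requires positive basic variables whose sizes differ superpolynomially. Dense noise destroys any tiny slack written into the input. We therefore make the simplex method *produce* tiny slacks as it runs.

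The program contains a counter in the spirit of Klee and Minty [12]. It has $k$ levels, and level $\ell$ works at scale $\varepsilon^\ell$, where $\varepsilon=2^{-\Theta(k)}$. Before a level uses the deeper levels, it calibrates each of their rows. A gadget locates the row's current slack on a grid by ratio tests, and then subtracts all but an $\varepsilon$ fraction of it. Pivots at scale $\varepsilon^\ell$ change the effect of the noise only in proportion to $\varepsilon^\ell$, so the calibration survives them. It is undone before the next coarser pivot and redone when needed.

Each level multiplies the number of rows by about 4 and the number of pivots by $2^k$. The same exchange of a constant factor in size for a polynomial factor in precision underlies Karmarkar–Karp differencing [10]. Programming the pivots through the dual prices is in the spirit of lower bounds built from Markov decision processes [8].

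Sections 2–5 prove Theorem 1 and Corollary 2. Section 6 proves Theorem 3 and can be read independently.

## 2. The construction

We first work in the form
$$\max c^Tx\quad\text{subject to}\quad Ax+s=b,\qquad x,s\ge0.$$
The $x_j$ are the *structural* variables. Given a *price* $y_\rho$ for each row $\rho$, put
$$\operatorname{gain}(x_j)=c_j-\sum_\rho A_{\rho j}y_\rho,\qquad \operatorname{gain}(s_\rho)=-y_\rho .$$
The prices of a basis are those that give every basic variable gain zero. We specify a column and its objective coefficient by writing its gain as an affine function of $y$.

Each variable also has a positive *weight*. Its *score* is its weight times its gain. The *weighted rule* enters a variable of largest positive score. This is Dantzig's rule after a rescaling, carried out in Section 5.

Fix $k\ge2$ and put
$$K=k^2,\qquad \varepsilon=10^{-10k},\qquad \omega=\varepsilon^5,\qquad \Gamma=\varepsilon^2\mathbb Z\cap[\tfrac1{200},\tfrac1{50}].$$
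Both endpoints of the interval belong to $\Gamma$. All constants in $O(\cdot)$ are absolute. We write $a\pm\eta$ for a number in $[a-\eta,a+\eta]$.

### Rows

Each row is a *switch* or a *dial*, and has a *level* in $\{0,\dots,k-1\}$. The switches are grouped into *stages* $0,\dots,K-1$.

1. Stage $\ell k+j$, where $0\le j<k$, has four *main switches* $v_1,v_2,v_3,v_4$. They have level $\ell$ and right-hand side $400^{k-1-j}$.
2. For $\ell=k-2,\dots,0$ in turn, and for every row $\rho$ of level greater than $\ell$, create a *gadget* $(\ell,\rho)$ of level $\ell$ with *target* $\rho$. It has three new rows of level $\ell$. One is a dial $D$ with $b_D=100b_\rho$. The others are a *lock switch* and an *unlock switch*, each with right-hand side $10^4b_\rho$. The gadget and its switches belong to stage $\ell k$.

Each stage lists its lock switches first, then $v_1,v_2,v_3,v_4$, then its unlock switches.

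The number $R_\ell$ of rows of level at least $\ell$ satisfies $R_\ell=4R_{\ell+1}+4k$ and $R_k=0$. So there are $m=R_0\le8^k$ rows. Also $1\le b_\rho\le(4\cdot10^6)^{k-1}$. Hence
$$m\le\sum_\rho b_\rho\le\frac1{100\varepsilon}.\tag{1}$$

### Columns

Each stage and each gadget has a *signal*, which is an affine function of the prices. Stage 0 has signal $a_0=1$. If $v_1,\dots,v_4$ are the main switches of stage $i$, then stage $i+1$ has signal
$$a_{i+1}=(1+\varepsilon)(y_{v_1}-y_{v_2}+y_{v_3}-y_{v_4})-\varepsilon .$$
A gadget has signal
$$a=(1+\varepsilon)(y_{\rm lock}-y_{\rm unlock})-\varepsilon .$$

Each switch $v$ has one structural variable $x_v$. A gadget with dial $D$, target $\rho$ and signal $a$ has a *probe* $p_t$ and a *latch* $f_t$ for every $t\in\Gamma$.

| Variable | Gain | Weight |
|---|---|---|
| $x_v$, for $v$ in stage $i$ | $a_i-y_v$ | in $[1,2]$ |
| probe $p_t$ | $\omega t(1-t)\,a-y_D-t\,y_\rho$ | $\varepsilon^{-10}$ |
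| latch $f_t$ | $a-y_D-(t-\varepsilon/100)\,y_\rho$ | $4(1+\omega t(1-t))$ |
| any slack | minus the price of its row | $\varepsilon^{-14}$ |

The weights of the $x_v$ are distinct multiples of $1/m$. Later stages have larger weights. Within a stage, switches earlier in the list have larger weights.

The *slope* of the latch $f_t$ is $\beta=t-\varepsilon/100\in[1/400,1/50]$. A structural variable has the level of its switch or gadget, and a slack has the level of its row. The number $d_0$ of structural variables satisfies $m\le d_0\le\varepsilon^{-3}$.

## 3. The schedule

We now describe the pivots that the rule will perform.

A switch $v$ is *on* if $x_v$ is basic, and *off* otherwise. To turn it on, $x_v$ replaces $s_v$ in the basis. To turn it off, $s_v$ replaces $x_v$.

**Run($i$).** Go through the switches of stage $i$ in order. Turn each one on, and then do the following before moving to the next.

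- After a lock switch, perform Lock on its gadget.
- After $v_1$ or $v_3$, if $i<K-1$, perform Run($i+1$).
- After $v_2$ or $v_4$, if $i<K-1$, *reset* stage $i+1$: turn all its switches off, in some order.
- After an unlock switch, *unlock* its gadget: $s_D$ replaces the basic latch.

**Lock.** Give $s_D$ position $0$, give $p_t$ position $t$, and give $s_\rho$ position $\infty$. Initially the two basic variables among these are $s_D$ and $s_\rho$.

- **(L1)** While some probe lies strictly between the two basic positions, such a probe replaces one of the two.
- **(L2)** The two basic variables are now probes $p_\alpha,p_{\alpha'}$ with $\alpha'=\alpha+\varepsilon^2$ (this will be proved). A latch $f_t$ with $t\in\{\alpha,\alpha'\}$ replaces $p_\alpha$.
- **(L3)** The slack $s_\rho$ replaces $p_{\alpha'}$.

A gadget is *active* during the pivots of Lock and during its unlocking pivot. It is *locked* between these, and *idle* otherwise. A *scheduled basis* is a basis from which Run(0), begun at the slack basis, makes a pivot. At such a basis, the states of the gadgets refer to that pivot.

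The following facts are immediate from the recursion.

- **(S1)** Run($i$) starts with all stages $\ge i$ off and their gadgets idle. It ends in the same state, except that all switches of stage $i$ are on.
- **(S2)** In each stage the switches that are on form an initial segment of the list. The only exception is a stage being reset, and then all later stages are off.
- **(S3)** Call level $\ell$ *ready* if all gadgets of smaller level are locked. Level $\ell$ is ready throughout Run($\ell k$), and whenever a structural variable of level $\ell$ is basic or entering.
- **(S4)** Gadgets of level $\ell$ are idle outside the executions of Run($\ell k$). During such an execution, no variable of smaller level enters or leaves.

By (S3), while a gadget $(\ell,\rho)$ is active, no structural variable of level greater than $\ell$ is basic.

**Proposition 4.** There is an absolute constant $C_0$ such that the following holds. Change every entry of $A,b,c$, including the zeros, by at most $\tau=2^{-C_0k}$. Then the weighted rule, started at the slack basis, performs Run(0). Every pivot that turns a switch on or off is nondegenerate.

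Run(0) contains $2^{K-1}$ executions of Run($K-1$), each with four switch pivots. So the proposition gives more than $2^{k^2}$ nondegenerate pivots.

## 4. Proof of Proposition 4

### 4.1 Scheduled bases are well conditioned

**Lemma 5.** In the unperturbed program, every scheduled basis matrix $B$ is nonsingular and satisfies $\|B^{-1}\|\le2^{O(k)}$.

*Proof.* We solve $B^Ty=z$ for an arbitrary $z$ with $\|z\|_\infty\le1$. A row whose slack is basic has $|y_\rho|\le1$.

Let $g_i$ be the linear part of $a_i$ evaluated at $y$, so $g_0=0$. A switch of stage $i$ that is on has $y_v=g_i\pm1$.

Suppose some stage after $i$ has a switch that is on. By (S2) and (S3), the on switches of stage $i$ form an initial segment, and its other switches have basic slacks. In the alternating sum defining $g_{i+1}$, all copies of $g_i$ then cancel except at most one. Thus
$$|g_{i+1}|\le(1+\varepsilon)(|g_i|+4).$$
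Since $(1+\varepsilon)^K\le2$, every switch that is on has $|y_v|=O(K)$.

If a gadget is active, its dial and target prices solve a $2\times2$ system with right-hand side $O(K)$. The entries of this system are at most 1, and its determinant is at least $\varepsilon^2$ in absolute value. So these prices are $O(K/\varepsilon^2)$.

Finally, solve for the dials of locked gadgets in order of decreasing level. Each satisfies $|y_D|\le O(K)+|y_\rho|/50$. Hence $\|y\|_\infty=O(K/\varepsilon^2)$. ∎

All dimensions, entries and weights are $2^{O(k)}$. So for $C_0$ large, every scheduled basis is also a basis of the perturbed program, with inverse of norm $2^{O(k)}$. Moreover, the perturbation changes each score and each coefficient of the simplex tableau by at most $\varepsilon^{10}$.

### 4.2 The entering variable

**Lemma 6.** At a scheduled basis of the perturbed program, the weighted rule chooses a variable that the schedule allows to enter. Its score exceeds $1/2$.

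*Proof.* We compute in the unperturbed program. It suffices to find an allowed variable whose score is at least 1 and exceeds the score of every disallowed variable by at least $\varepsilon^9$.

By induction over the stages, a switch that is on has price 1, unless its stage is being reset, in which case it has price $-\varepsilon$. A locked gadget therefore has signal 1. Its dial has price $y_D=1-\beta y_\rho$, where $\beta$ is the slope of its basic latch.

Let $Y$ be the maximum of 1 and the absolute prices of all rows other than locked dials. Downward induction on the level gives
$$|y_D-1|\le Y/25\qquad\text{for every locked dial }D.\tag{2}$$

**Case A: a slack is scheduled to enter.** There are three situations.

- During a reset, $Y=1$. The rows with negative price are exactly the on switches of the stage being reset. Their price is $-\varepsilon$.
- Before unlocking, the gadget has signal $-\varepsilon$ and $y_\rho=0$. So $Y=1$, and $y_D=-\varepsilon$ is the only negative price.
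- Before (L3), we have $y_D+\beta y_\rho=1$ and $y_D+\alpha'y_\rho=\omega\alpha'(1-\alpha')$, with $\varepsilon/100\le\alpha'-\beta\le\varepsilon/100+\varepsilon^2$. Hence $y_\rho=-Y$ and $50/\varepsilon\le Y\le100/\varepsilon$. By the first equation and (2), every other price has absolute value at most $Y/2$.

In each situation the scheduled slacks have score at least $\varepsilon^{-13}$, and every other slack has at most half their score. All prices are at most $100/\varepsilon$ in absolute value. So structural variables have gain at most $\varepsilon^{-2}$ and score at most $\varepsilon^{-12}$. This settles Case A.

**Case B: a structural variable is scheduled to enter.** If a gadget is active, it is in (L1) or about to perform (L2), and its signal is 1. Let $\alpha<\alpha'$ be its basic positions, reading $\alpha'$ as $1-\alpha$ when that position is $\infty$. Direct substitution gives
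$$y_D=\omega\alpha\alpha',\qquad y_\rho=\omega(1-\alpha-\alpha'),\qquad \operatorname{gain}(p_t)=\omega(t-\alpha)(\alpha'-t).\tag{3}$$

Whether or not a gadget is active, we thus have $Y=1$, and all prices lie in $[0,1.04]$. No slack has positive gain. Every signal equals either 1 or $-\varepsilon\pm2\omega$, and a column with negative signal has negative gain. The nonbasic columns with signal 1 are of three kinds.

*Columns of locked gadgets.* The probes have negative gain by (2). A latch of slope $\beta'$ has gain $(\beta-\beta')y_\rho\le1.04/50$ and weight at most 5. Its score is below $1/2$.

*Off switches of stages whose Run is in progress.* These have gain 1, so their scores lie in $[1,2]$. The largest belongs to the next switch of the innermost Run, by a margin of at least $1/m$. This proves the lemma when no gadget is active.

*Columns of the active gadget.* By (3), a probe strictly between the basic positions has score at least $\varepsilon^{-10}\omega\varepsilon^4=1/\varepsilon$. Other probes have nonpositive score, and latches have score at most 5. This proves the lemma during (L1).

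It remains to treat (L2), where $\alpha'=\alpha+\varepsilon^2$. Put
$$u_t=\omega t(1-t),\qquad h_t=\omega(t-\alpha)(t-\alpha'),\qquad \kappa=\varepsilon y_\rho/100 .$$
All three lie in $[0,\omega]$. By (3), the score of $f_t$ is
$$4(1+u_t)(1-u_t-h_t+\kappa)=4(1+\kappa-h_t)\pm8\omega^2 .$$
Here $h_t=0$ for $t\in\{\alpha,\alpha'\}$, and $h_t\ge2\varepsilon^9$ otherwise. So $f_\alpha$ and $f_{\alpha'}$ have score above 3. They beat every other latch by at least $8\varepsilon^9-16\varepsilon^{10}\ge\varepsilon^9$. ∎

### 4.3 Calibration

The basic variables can be far smaller than $\tau$, so the ratio test needs a finer argument.

Write the perturbed constraints as $(A+E)x+s=b+e$. For a feasible point $(x,s)$ of this system and a row $\rho$ of level at least $\ell$, define
$$r^\ell_\rho=s_\rho+\sum_{j:\ \operatorname{level}(j)\ge\ell}A_{\rho j}x_j .$$
This uses the *unperturbed* matrix. It is the right-hand side that the levels $\ge\ell$ effectively see.

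The coefficients of each signal sum to zero and involve rows of a single level. So each column of level at least $\ell$ has sum at least 1 over the rows of level at least $\ell$. Therefore
$$\sum_{\operatorname{level}(j)\ge\ell}x_j\ \le\sum_{\operatorname{level}(\rho)\ge\ell}r^\ell_\rho .\tag{4}$$

At level 0 we have
$$r^0=b+e-Ex.\tag{5}$$
For $C_0$ large, (1), (4) and (5) give $\|x\|_1\le1/\varepsilon$ and $r^0_\rho=b_\rho\pm\varepsilon$ on the whole feasible set. In particular, that set is bounded.

Now consider a gadget $(\ell,\rho)$ with dial $D$. The quantity $r^\ell_D$ is the sum of $s_D$ and the gadget's structural variables. These are the only structural variables of level $\ell$ that occur in row $\rho$. Hence
$$r^{\ell+1}_\rho=\begin{cases}r^\ell_\rho&\text{if the gadget is idle,}\\ r^\ell_\rho-\beta r^\ell_D&\text{if it is locked with slope }\beta.\end{cases}\tag{6}$$

Assume from now on that the rule has followed the schedule up to its current vertex. A *path point* is a point on the path so far, or on the edge from the current vertex along which a scheduled variable enters.

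**Lemma 7.** Suppose an execution of Run($\ell k$) starts at a vertex where $r^\ell_\rho\le2\varepsilon^\ell b_\rho$ for all rows of level at least $\ell$. Then at all path points of this execution, each $r^\ell_\rho$ is within $\varepsilon^{\ell+3}$ of its starting value.

*Proof.* Fix such a point. Let $X$ be the sum of its structural variables of level at least $\ell$. Let $\Delta$ be the largest absolute difference between an $r^\ell_\rho$ at this point and at the start.

By (S1) and (S4), the variables summed in $X$ are the only ones that were nonbasic at the start and can be nonzero now. The starting basis has inverse of norm $2^{O(k)}$. So $x$ differs from its starting value by at most $2^{O(k)}X$ in the 1-norm.

By (5), each $r^0_\rho$ has changed by at most $\tau2^{O(k)}X$. The gadgets of smaller level have stayed locked with the same latches. Applying (6) $\ell$ times gives
$$\Delta\le2^\ell\tau\,2^{O(k)}X\le\varepsilon^6X$$
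for $C_0$ large. On the other hand, (4) and (1) give $X\le\varepsilon^{\ell-1}+\Delta/\varepsilon$. Thus $\Delta\le\varepsilon^{\ell+5}+\varepsilon^5\Delta$, and the lemma follows. ∎

Put $\eta_\ell=200(\ell+1)\varepsilon$. This is less than $1/10$ for every level.

**Lemma 8.** The following hold at every path point.

- **(a)** If level $\ell$ is ready, then $r^\ell_\rho=(1\pm\eta_\ell)\varepsilon^\ell b_\rho$ for all rows of level at least $\ell$.
- **(b)** If gadget $(\ell,\rho)$ is locked, then $r^{\ell+1}_\rho=(1\pm\eta_{\ell+1})\varepsilon^{\ell+1}b_\rho$.

*Proof.* We have already proved (a) for $\ell=0$. Statement (b) for $\ell$ implies (a) for $\ell+1$. It remains to derive (b) from (a) for the same $\ell$.

Consider the vertex just before the gadget's most recent step (L2). There
$$r^\ell_D=p_\alpha+p_{\alpha'},\qquad r^\ell_\rho=\alpha p_\alpha+\alpha'p_{\alpha'} .$$
The chosen latch has slope $\beta=t-\varepsilon/100$ with $t\in\{\alpha,\alpha'\}$. Using (a) and $b_D=100b_\rho$, we obtain at that vertex
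$$r^\ell_\rho-\beta r^\ell_D=\Big(\frac{\varepsilon}{100}\pm\varepsilon^2\Big)r^\ell_D=(1\pm100\varepsilon)(1\pm\eta_\ell)\,\varepsilon^{\ell+1}b_\rho .$$

By (S4), the present point belongs to the same execution of Run($\ell k$). By (a), Lemma 7 applies to this execution. So the left-hand side has since changed by at most $4\varepsilon^{\ell+3}$. The total relative error is at most $\eta_\ell+110\varepsilon+4\varepsilon^2\le\eta_{\ell+1}$. Now apply (6). ∎

We can now justify the assertion in (L2). When (L1) ends, Lemma 8(a) gives
$$\frac1{200}<\frac{r^\ell_\rho}{r^\ell_D}<\frac1{50}.$$
The basic pair $\{s_D,p_{1/200}\}$ would make this ratio at most $1/200$. The pair $\{p_{1/50},s_\rho\}$ would make it at least $1/50$. So the basic pair consists of two adjacent probes.

### 4.4 The leaving variable

By Lemma 6, the next entering variable is a scheduled one. For a pivot on a switch $v$, define the *block* to be $\{x_v,s_v\}$. For a pivot of an active gadget, the block consists of $s_D$, $s_\rho$ and the gadget's probes and latches.

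**Lemma 9.** Every basic variable outside the block is positive along the whole edge. For a pivot on a switch $v$, the sum $x_v+s_v$ is also positive along the whole edge.

*Proof.* Let $\ell$ be the largest ready level. By (S3), all structural variables of larger level vanish on the edge. For a row $\rho$ of level $j$, put $w_\rho=\varepsilon^jb_\rho$.

*Dials of level $j\le\ell$.* The sum of $s_D$ and the gadget's structural variables equals $r^j_D$. By Lemma 8(a) it lies in $[w_D/2,2w_D]$.

*Switches of level $j\le\ell$.* We show that $x_v+s_v\in[w_v/2,2w_v]$, by downward induction on the stage. This sum differs from $r^j_v=(1\pm0.1)w_v$ by at most $1+\varepsilon$ times the sum of the structural variables whose signal involves $y_v$. There are three possibilities for those variables, if there are any.

- If $v$ is a lock or unlock switch, they belong to its gadget, and $w_D=w_v/100$.
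- If $v$ is a main switch and the next stage has the same level, they belong to four switches, each with $w=w_v/400$.
- If $v$ is a main switch and the next stage has level $j+1$, then $w_v=\varepsilon^j$. By (1), the switches of that stage have total $w$ at most $w_v/100$.

In each case the variables sum to at most $2w_v/100$. This follows from the bound for dials, from the induction hypothesis, or because they vanish. The claim for $v$ follows.

Outside the block, each of the sums just considered contains exactly one basic variable, and its other terms are zero. That basic variable is therefore positive.

*Rows of level greater than $\ell$.* Here $s_\rho=r^{\ell+1}_\rho$. If $s_\rho$ is outside the block, then gadget $(\ell,\rho)$ is idle or locked. So $s_\rho>0$ by (6) and Lemma 8. ∎

The feasible set is bounded, so some variable leaves. By Lemma 9 it belongs to the block.

For a switch pivot the block contains only one basic variable. That variable leaves, and the pivot is nondegenerate. In (L1), the schedule allows either basic variable of the block to leave.

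In the three remaining cases we show that one of the two basic variables of the block increases, so the other must leave. In the unperturbed program, (5) and (6) show that $r^\ell_D$ and $r^\ell_\rho$ are constant in the pivot direction. This gives the following rates per unit of the entering variable.

| Step | Entering | Increasing variable | Rate | Leaving |
|---|---|---|---|---|
| (L2) | latch | $p_{\alpha'}$ | $(\alpha-\beta)/\varepsilon^2\ge1$ | $p_\alpha$ |
| (L3) | $s_\rho$ | latch | $1/(\alpha'-\beta)\ge1$ | $p_{\alpha'}$ |
| unlock | $s_D$ | $s_\rho$ | $\beta\ge1/400$ | latch |

The perturbation changes these rates by at most $\varepsilon^{10}$, so they stay positive. Thus the next pivot follows the schedule.

The slack basis is feasible because $b_\rho\ge1>\tau$. Induction on the number of pivots now proves Proposition 4. ∎

## 5. Proofs of Theorem 1 and Corollary 2

**Removing the weights.** Substitute $x_j=\lambda_jx'_j$, where $\lambda_j$ is the weight of $x_j$, and multiply every row by $\varepsilon^{14}$. The gains of the new variables and slacks are the old scores. So the weighted rule becomes Dantzig's rule. The new entries are $2^{O(k)}$, and Proposition 4 covers all entrywise perturbations of size at most $\varepsilon^{14}\tau$.

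**The instance.** Add $d-d_0$ dummy variables, each with objective coefficient zero and constraints $0\le x_j\le1$. Write all constraints, including the sign constraints, as inequalities. There are $m+d+(d-d_0)\le2d$ of them.

Divide the constraints and the objective by a common factor $H=2^{O(k)}$ so that all have norm at most 1. This does not affect the rule, and it defines $(\bar A,\bar b,\bar c)$.

**The perturbation.** Apply a perturbation of spectral norm at most $2^{-Ck}$ and multiply back by $H$. Put $\theta=H2^{-Ck}$. The sign constraints now read
$$u:=g+(I-G)x\ge0,\qquad\text{where }\|G\|,\|g\|\le\theta .$$
Use $u$ as the variables, so that $x=(I-G)^{-1}(u-g)$. This change of coordinates preserves the slack of every constraint, so it preserves the choices of Dantzig's rule.

The result is a program in the form of Section 2. Its slack basis corresponds to the basis of perturbed sign constraints. Since the unperturbed rows and objective have norm at most $H$, each entry is within $O(H\theta)$ of its unperturbed value. For $C$ large, this is at most $\varepsilon^{14}\tau$.

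It remains to check that the dummies do not interfere. Suppose they are nonbasic and their upper-bound slacks are basic, as they are initially. Then their upper-bound rows have price zero. By Section 4, the other prices and the values of the non-dummy variables are $2^{O(k)}$ along the schedule.

So for $C$ large, each dummy has gain at most $2^{O(k)}\theta<1/2$, and by Lemma 6 it does not enter. Each upper-bound slack stays above $1-2^{O(k)}\theta>0$ and does not leave. The rule therefore performs Run(0). This proves Theorem 1. ∎

**Gaussian noise.** A $p\times q$ matrix of independent standard Gaussians has spectral norm at most $\sqrt p+\sqrt q+t$ with probability at least $1-e^{-t^2/2}$ [7, Theorem II.13]. Taking $t=\sqrt d$, the noise has norm at most $5\sigma\sqrt d\le5d^{-\delta}$ with probability at least $1-e^{-d/2}$.

Apply Theorem 1 with $k=\lfloor\delta\log_2d/(2C)\rfloor$. For large $d$ we have $2^{-Ck}\ge d^{-\delta/2}\ge5d^{-\delta}$. This proves Corollary 2. ∎

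## 6. The network simplex algorithm

Columns cannot be rescaled in a network, so we need a different construction. We first use small integer costs and add the noise at the end.

### 6.1 The network

Let $q\ge4$ be even and put $M=4q$. There is a root, and there are layers $t=0,\dots,q$. Each layer has two *units*. A unit in layer $t$ has one node for each index $j=2t,\dots,2q$. This gives $2(q+1)^2+1$ nodes.

A unit in an odd layer has both units of the previous layer as *predecessors*. The two units of an even layer $t\ge2$ have one predecessor each in layer $t-1$, and these are distinct. *Successor* is the converse relation.

Define
$$c_t(j)=M+t+(M-t)(j-2t).$$
Each non-root node chooses a parent. Node $j$ of a unit in layer $t$ has these options:

- its *home* option, of cost 0, is node $j-1$ of the same unit, or the root if $j=2t$;
- for each predecessor, a *link* of cost $c_t(j)$ leads to node $j$ of that predecessor.

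Each option is an uncapacitated arc. Nodes in even layers are sources, and their arcs point to the parent. Nodes in odd layers are sinks, and their arcs point away from the parent. The graph is simple and has no antiparallel arcs.

Order the non-root nodes so that possible parents come first. Give the $i$th node supply or demand $3^{-i}$, and let the root balance the total.

Any choice of parents gives a spanning tree. The supply or demand of each node exceeds that of all later nodes together, so every tree arc carries positive flow in its own direction. Each such tree is thus a nondegenerate feasible basis. Changing one parent gives an adjacent such basis. Consequently, **entering an unused option of a node simply changes that node's parent.**

Take potentials with $\pi(\text{root})=0$ and reduced costs $c(u,v)-\pi(u)+\pi(v)$. Define the *height* of a node to be $h=-\pi$ at sources and $h=\pi$ at sinks. The root has height 0. Then
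$$h(v)=\begin{cases}h(\text{parent})&\text{if }v\text{ uses its home option},\\ -h(\text{parent})-c_t(j)&\text{if }v\text{ uses a link}.\end{cases}$$
The *gain* of an option is the increase in the node's height if it takes that option. It equals minus the reduced cost, so Dantzig's rule chooses an option of largest gain.

For $t\ge1$ and $2t\le j\le2q$, put
$$g_t(j)=c_{t-1}(j)-c_t(j)=2M+1+j-4t .$$
This is strictly increasing in $j$. We will use
$$g_t(j)>5q,\qquad c_t(2t)=M+t\le5q,\qquad c_t(j)\ge8q\quad\text{for }j>2t.\tag{7}$$

### 6.2 The pivots

We distinguish three states of a unit in layer $t$.

| State | Options used | Height of node $j$ |
|---|---|---|
| resting | all home | $0$ |
| armed | all link to one resting predecessor | $-c_t(j)$ |
| held | all link to one armed predecessor | $g_t(j)$ |

A tree is *stable* if every unit is in one of these states and every successor of an armed unit is held by that unit.

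In a stable tree, only home options of armed units have positive gain. In layer $t$, this gain is $M+t$ at the first node and $M-t$ at the other nodes. So the rule chooses the first node of an armed unit $U$ in the deepest layer that has one. We say that $U$ *fires*.

**Lemma 10.** When $U$ fires, the rule reaches a new stable tree. In it, $U$ is resting, its successors are armed, and their successors are held. All other units are unchanged.

*Proof.* Let $U$ lie in layer $t$. No deeper unit is armed, so all layers from $t+2$ on are resting. Statements below about layers beyond $q$ are vacuous.

*First, the nodes of $U$ go home in increasing order.* Suppose nodes $2t,\dots,j$ have done so, where $j<2q$, and nothing else has changed. The home option of node $j+1$ has gain $c_t(j+1)\ge8q$. We compare it with all other options.

- Later nodes of $U$ have home gain $M-t$. All links of $U$ have nonpositive gain.
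- In a successor of $U$, node $i$ has height $-c_{t+1}(i)$ if $i\le j$, and height $g_{t+1}(i)$ otherwise. Its home gain is at most $M+t+1\le5q$, and its links have nonpositive gain.
- In a successor of a successor, the only positive gains are link gains $g_{t+2}(i)$ with $i\le j$. These satisfy $g_{t+2}(i)<c_{t+1}(i)<c_t(i)<c_t(j+1)$.
- All other gains are unchanged, and so at most $5q$.

Thus node $j+1$ goes home next. At the end, $U$ is resting and its successors are armed.

*Second, their successors become held.* Each such unit $W$ now has exactly one armed predecessor. Indeed, if $t$ is even then $W$ has only one predecessor, and if $t$ is odd then $U$ has only one successor.

Suppose the nodes of $W$ above index $j$ link to that predecessor and the others are home. A home node $i$ has link gain $g_{t+2}(i)>5q$, which is largest at $i=j$. The linked nodes have no option of positive gain. Outside the units $W$, all gains are at most $5q$.

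So the nodes of each $W$ link in decreasing order, with the two units possibly interleaved, until every $W$ is held. The resulting tree is stable. ∎

Start from a stable tree in which layer 1 is armed, layer 2 is held, and all other layers are resting. By Lemma 10, an armed unit stays armed until it fires. The algorithm cannot stop while a unit is armed, and it cannot cycle because its pivots are nondegenerate. So every arming is followed by a firing.

A firing in an odd layer arms one unit of the next layer. A firing in an even layer $t<q$ arms two. Layer $t\ge1$ therefore fires $2^{\lceil t/2\rceil}$ times, and the run has at least $2^{q/2}$ pivots. This holds for every way of breaking ties.

### 6.3 Adding the noise

A step from a node to its parent lowers the layer, lowers the index, or reaches the root. So a tree path to the root has at most $3q+1$ arcs, and a pivot cycle has at most $8q$ arcs.

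Change each cost by at most $1/(20q)$. Every gain then changes by at most $2/5$. The original gains are integers, so an option of largest perturbed gain also has largest original gain. The lower bound therefore survives every such change.

**Proof of Theorem 3(a).** All costs lie in $[0,11q^2]$. Replace a cost $c$ by a uniform sample from $[c,c+1/(20q)]$, divided by $12q^2$. The new costs lie in $[0,1]$ and have density $\phi=240q^3$. Since $N=\Theta(q^2)$, the claim follows. ∎

**Proof of Theorem 3(b).** Replace each link of cost $c$ by a directed path of $2q^5c$ arcs, whose inner nodes have supply zero. Keep the home arcs. The network now has $N=O(q^9)$ nodes and $O(N)$ arcs. Draw all costs independently and uniformly from $[0,1]$.

A spanning tree omits at most one arc from each path. Build the initial tree by omitting one arc from each unused option. The reduced cost of an omitted arc is the cost of its whole pivot cycle. A pivot empties exactly one old option, and it does not matter which arc of that option leaves. So the algorithm makes the same nondegenerate pivots as on the original network, with each option's cost replaced by the total cost of its path.

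The path for a link of cost $c$ has expected cost $q^5c$ and at most $22q^7$ arcs. By Hoeffding's inequality, its cost deviates from the mean by more than $q^4/20$ with probability at most $2e^{-q/4400}$. A home arc has cost at most $1\le q^4/20$.

There are $O(q^2)$ options. So with probability $1-o(1)$, after division by $q^5$, every option's cost is within $1/(20q)$ of its original value. The algorithm then makes at least $2^{q/2}=2^{\Omega(N^{1/9})}$ pivots. ∎

## 7. What remains open

Theorem 1 rules out a polynomial smoothed bound, but it does not determine the true growth rate, which may be larger than quasi-polynomial. Both theorems concern Dantzig's rule from a starting basis fixed in advance. They do not cover steepest-edge or greatest-improvement pivoting, or methods that first move to a specially chosen vertex. The construction suggests trying to make those rules calibrate their own slacks as well.

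## References

1. E. Bach, A. E. Black, S. Huiberts, S. Kafer. Beyond smoothed analysis: analyzing the simplex method by-the-book. STOC 2026. arXiv:2510.21613.
2. E. Bach, S. Huiberts. Optimal smoothed analysis of the simplex method. FOCS 2025. arXiv:2504.04197.
3. T. Brunsch, K. Cornelissen, B. Manthey, H. Röglin, C. Rösner. Smoothed analysis of the successive shortest path algorithm. *SIAM J. Comput.* 44 (2015).
4. M. Christ, M. Yannakakis. The smoothed complexity of policy iteration for Markov decision processes. STOC 2023. arXiv:2212.00083.
5. K. Cornelissen, B. Manthey. Smoothed analysis of the minimum-mean cycle canceling algorithm and the network simplex algorithm. 2015. arXiv:1504.08251.
6. D. Dadush, S. Huiberts. A friendly smoothed analysis of the simplex method. *SIAM J. Comput.* 49 (2020).
7. K. R. Davidson, S. J. Szarek. Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces*, Vol. I, 2001.
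8. O. Friedmann, T. D. Hansen, U. Zwick. Subexponential lower bounds for randomized pivoting rules for the simplex algorithm. STOC 2011.
9. S. Huiberts, Y. T. Lee, X. Zhang. Upper and lower bounds on the smoothed complexity of the simplex method. *TheoretiCS* (2025). arXiv:2211.11860.
10. N. Karmarkar, R. M. Karp. The differencing method of set partitioning. Technical report, UC Berkeley, 1982.
11. T. Kitahara, S. Mizuno. A bound for the number of different basic solutions generated by the simplex method. *Math. Program.* 137 (2013).
12. V. Klee, G. J. Minty. How good is the simplex algorithm? In *Inequalities III*, 1972.
13. D. A. Spielman, S.-H. Teng. Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time. *J. ACM* 51 (2004).
14. R. Vershynin. Beyond Hirsch conjecture: walks on random polytopes and smoothed complexity of the simplex method. *SIAM J. Comput.* 39 (2009).
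15. N. Zadeh. A bad network problem for the simplex method and other minimum cost flow algorithms. *Math. Program.* 5 (1973).
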